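\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Dynamical characterization of contact forms]{A dynamical characterization of contact forms\\ on rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a rational homology $3$-sphere, the periods, rotation numbers and link types of the closed Reeb orbits determine a contact form up to diffeomorphisms and conformal factors arbitrarily $C^0$-close to $1$. No genericity is assumed. It follows that the interior of a star-shaped domain in $\R^4$ with finitely many closed characteristics is symplectomorphic to an open ellipsoid, and that the contact structure and the contact volume are invariants of topological conjugacy. The same method shows that every contact form on such a manifold whose Reeb flow has zero entropy is a uniform limit of integrable ones. This answers a question of Katok for these flows, in the $C^0$-topology on contact forms.
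\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A contact form on a closed $3$-manifold produces a flow, and one would like to know how much of the form can be read back from that flow. The first answers concerned the contact structure. Hofer, Wysocki and Zehnder~\cite{HWZ} recognized the tight $3$-sphere from properties of closed Reeb orbits, and Hryniewicz, Licata and Salom\~ao~\cite{HLS} did the same for the universally tight lens spaces. Their data are the knot type of one closed orbit, the rotation of the linearized flow along it, and the way other closed orbits link with it. A second characterization of lens spaces, due to Hutchings and Taubes~\cite{HT} in the nondegenerate case, reads as follows; rotation numbers are defined below.

\begin{theorem}[Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu~\cite{two}]\label{thm_two}
Suppose that a Reeb flow on a closed connected $3$-manifold has exactly two prime closed orbits, with periods $T_1,T_2$. Then $T_1/T_2$ is irrational, the manifold is a lens space with fundamental group of some order $p\geq1$, and the orbits are the cores of a genus one Heegaard splitting. Their linking number is $1/p$, and their rotation numbers are $T_1/(pT_2)$ and $T_2/(pT_1)$.
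\end{theorem}

These results single out particular contact structures and leave the contact form undetermined. The purpose of this paper is to show that data of the same kind, collected over all closed orbits, determine an arbitrary contact form on a rational homology sphere up to an arbitrarily $C^0$-small error.

\subsection{Preliminary notions}

Throughout, $M$ and $M'$ are closed connected $3$-manifolds with vanishing first rational homology, oriented by the contact forms they carry. Forms and vector fields are smooth. We write $R$ for the Reeb vector field of $\lambda$, $\P(\lambda)$ for the set of its prime closed orbits, $T(\gamma)$ for the period of $\gamma$, and $\M$ for the set of invariant Borel probability measures. All measures are finite and non-negative unless called signed, and $|\mu|$ is the total mass of $\mu$. The measure $\lambda\wedge d\lambda$ is denoted by $\vv$, and $\vol(\lambda)=|\vv|$.

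The \emph{contact Banach--Mazur distance}, compare~\cite{RZ,SZ}, is the pseudo-metric
\[
d(\lambda,\lambda')=\inf\{\|f\|_{C^0} : \psi^*\lambda'=e^f\lambda \text{ for a diffeomorphism } \psi:M\to M'\}\in[0,\infty].
\]
If it is finite then the contact structures are isomorphic. It vanishes precisely when there are contactomorphisms $\psi_n$ with $\psi_n^*\lambda'\to\lambda$ uniformly. Let $\X$ be the associated complete metric space, whose points are classes of Cauchy sequences of contact forms. The volume extends continuously to $\X$.

Distinct closed orbits have a rational linking number. The \emph{rotation number} $\lk(\gamma,\gamma)\in\R$ of a closed orbit is the mean number of turns per period of the linearized flow, measured against the rational Seifert framing. We identify $\gamma$ with the invariant measure of mass $T(\gamma)$ that it carries. Then $\lk(\gamma,\cdot)$ extends to a continuous linear function of invariant measures, see \S\ref{ssec_linking}. A \emph{weighted link} is a finite sum $\Gamma=\sum w_\gamma\gamma$ of prime closed orbits with rational weights $w_\gamma>0$. It is \emph{positive} if $\lk(\Gamma,\mu)>0$ for all $\mu\in\M$.

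\begin{definition}
Contact forms $\lambda$ on $M$ and $\lambda'$ on $M'$ have the \emph{same marked spectrum} if there is a bijection $\P(\lambda)\to\P(\lambda')$, $\gamma\mapsto\gamma'$, such that
\begin{itemize}
\item[i)] $T(\gamma')=T(\gamma)$ and $\lk(\gamma',\gamma')=\lk(\gamma,\gamma)$ for all $\gamma$, and
\item[ii)] for each finite set $L\subset\P(\lambda)$, some orientation-preserving diffeomorphism $M\to M'$ takes every $\gamma\in L$ to $\gamma'$ as an oriented knot.
\end{itemize}
\end{definition}

\subsection{Characterizing contact forms}

\begin{theorem}\label{main1}
If $\lambda$ and $\lambda'$ have the same marked spectrum then $d(\lambda,\lambda')=0$.
\end{theorem}

The forms may be degenerate or overtwisted. One cannot conclude that they are diffeomorphic: Katok~\cite{katok} found ergodic Reeb flows on $S^3$ with two closed orbits, and by Theorem~\ref{thm_two} these have the marked spectrum of an ellipsoid.

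The proof has two steps. The first says that, as far as invariant measures can tell, $\lambda$ is the linking form of a weighted link.

\begin{proposition}\label{prop_links}
Let $\lambda$ be any contact form on $M$.
\begin{itemize}
\item[i)] For every $\epsilon>0$ there is a weighted link $\Gamma$ with $|\lk(\Gamma,\mu)-1|<\epsilon$ for all $\mu\in\M$.
\item[ii)] There is a constant $C=C(\lambda)$ with the following property. If $0<\epsilon<1$ and a weighted link $\Gamma$ satisfies $|\lk(\Gamma,\gamma)-T(\gamma)|<\epsilon T(\gamma)$ for all $\gamma\in\P(\lambda)$, then $|\lk(\Gamma,\mu)-1|\leq C\epsilon$ for all $\mu\in\M$.
\end{itemize}
\end{proposition}

The second step rebuilds $\lambda$ from such a link. One inflates thin tubes around $\Gamma$ until they carry nearly all the volume, and the limit no longer depends on the dynamics outside the tubes.

\begin{proposition}\label{prop_models}
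To every positive weighted link $\Gamma$ of a Reeb flow one can associate a point $S(\Gamma)\in\X$, of volume $\lk(\Gamma,\Gamma)$, so that the following hold.
\begin{itemize}
\item[i)] $S(\Gamma)$ depends only on the oriented link underlying $\Gamma$, with its components labelled by $w_\gamma$ and $\lk(\Gamma,\gamma)$, up to orientation-preserving diffeomorphism.
\item[ii)] If $e^{-K}<\lk(\Gamma,\mu)<e^K$ for all $\mu\in\M$ then $d(\lambda,S(\Gamma))\leq K$.
\item[iii)] If $\Gamma^0,\Gamma^1$ are positive weighted links of the same flow and $e^{-K}<\lk(\Gamma^1,\mu)/\lk(\Gamma^0,\mu)<e^K$ for all $\mu\in\M$, then $d(S(\Gamma^0),S(\Gamma^1))\leq K$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $\Gamma$ as in Proposition~\ref{prop_links}~i), with $\epsilon$ small, and let $\Gamma'$ be the corresponding weighted link of $\lambda'$. The bijection preserves periods, linking numbers and rotation numbers. Hence $\Gamma'$ satisfies the hypothesis of Proposition~\ref{prop_links}~ii) for $\lambda'$. By Proposition~\ref{prop_models} we have $S(\Gamma)=S(\Gamma')$, and this point is at distance $O(\epsilon)$ from both $\lambda$ and $\lambda'$.
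\end{proof}

The closest predecessor of Proposition~\ref{prop_links} is the work of Colin, Dehornoy, Hryniewicz and Rechtman~\cite{CDHR}. They control linking with all invariant measures for $C^\infty$-generic forms, using Irie's equidistribution theorem~\cite{irie}. Inequalities relating action and linking were found by Hutchings~\cite{mean} and by Bechara, Hryniewicz and Salom\~ao~\cite{BHS}, and linking of invariant measures was developed by Ghys~\cite{ghys}. From~\cite{irie} we take the idea of differentiating the Weyl law of~\cite{CGHR} along a family of forms. Here the family is obtained by inflating along possibly singular invariant measures, which leaves the flow unchanged in the limit and so requires no genericity. Proposition~\ref{prop_models} is a quantitative form of Giroux's uniqueness argument for open books~\cite{giroux}.

\subsection{Ellipsoids and lens spaces}

By a star-shaped domain we mean a compact $W\subset\R^4$ with smooth boundary transverse to the radial vector field. The standard Liouville form restricts to a contact form $\lambda_W$ on $\partial W$. For the ellipsoid $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\leq1\}$ this form descends to a contact form $\lambda_{a,b}$ on each lens space $L(p,q)$.

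\begin{corollary}\label{cor_ellipsoid}
\begin{itemize}
\item[i)] If a contact form $\lambda$ on a closed connected $3$-manifold has exactly two prime closed orbits, then $d(\lambda,\lambda_{a,b})=0$ for some $L(p,q)$, with $a=pT_1$ and $b=pT_2$.
\item[ii)] If $\lambda_W$ and $\lambda_{W'}$ have the same marked spectrum, then for each $s>1$ there is a symplectomorphism $\Phi$ of $\R^4$ with $s^{-1}W\subset\Phi(W')\subset sW$. In particular all symplectic capacities of $W$ and $W'$ agree.
\item[iii)] If $\partial W$ has finitely many closed characteristics, then the interior of $W$ is symplectomorphic to the interior of an irrational ellipsoid.
\end{itemize}
\end{corollary}

\begin{proof}
i) By Theorem~\ref{thm_two}, an orientation-preserving diffeomorphism identifies the two orbits with the oriented coordinate circles of some $L(p,q)$. These are the only prime closed orbits of $\lambda_{a,b}$, and the periods and rotation numbers agree. So Theorem~\ref{main1} applies.

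ii) View $\lambda_W,\lambda_{W'}$ as forms on the standard contact $S^3$. A contactomorphism given by Theorem~\ref{main1} lifts to a homogeneous symplectomorphism of $\R^4\setminus\{0\}$ with the required inclusions. The group of co-orientation preserving contactomorphisms of $S^3$ is connected~\cite{eli}, so the lift is generated by a homogeneous Hamiltonian. Cut this Hamiltonian off near the origin.

iii) A Reeb flow on $S^3$ has two or infinitely many prime closed orbits~\cite{infty}. So by the proof of i) we may apply ii) with $W'=E$ an irrational ellipsoid. Take a strictly increasing sequence $r_n\to1$. Rescaling the maps $\Phi$ gives symplectic embeddings $f_n:r_nE\to{\rm int}\,W$ whose images exhaust ${\rm int}\,W$, each image lying in the interior of the next. The space of symplectic embeddings of a $4$-dimensional ellipsoid into the interior of another is connected~\cite{mcduff}. Thus $f_{n+1}^{-1}f_n$ extends to a compactly supported symplectomorphism of ${\rm int}(r_{n+1}E)$. Precomposing $f_{n+1}$ with it, we arrange inductively that $f_{n+1}$ extends $f_n$. The union of the $f_n$ is the desired map.
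\end{proof}

\subsection{Topological equivalence and zero entropy}

The marked spectrum is a topological invariant of the flow. This leads to the following statement, proved in \S\ref{sec_top}.

\begin{theorem}\label{main2}
Let $h:M\to M'$ be a homeomorphism taking oriented Reeb orbits of $\lambda$ to oriented Reeb orbits of $\lambda'$. Then $\ker\lambda$ and $\ker\lambda'$ are contactomorphic. If $h$ preserves the periods of closed orbits, for instance if it conjugates the flows, then $d(\lambda,\lambda')=0$ and in particular $\vol(\lambda)=\vol(\lambda')$.
\end{theorem}

For Anosov Reeb flows the first assertion is due to Barthelm\'e, Bowden and Mann~\cite{BM}. Edtmair and Seyfaddini~\cite{ES} proved invariance of helicity under conjugacies that preserve volume and orientation. Neither is assumed of $h$ here.

Katok asked whether, in low dimensions, every conservative system with zero topological entropy is a limit of integrable systems. The question is a starting point of the program of Bramham and Hofer~\cite{BH}. Bramham~\cite{bramham} showed that irrational pseudo-rotations of the disk are uniform limits of periodic diffeomorphisms; see also~\cite{lecalvez}. Following~\cite{GHS}, call a contact form \emph{Bott-integrable} if its Reeb flow preserves a non-constant Morse--Bott function.

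\begin{theorem}\label{main3}
If the Reeb flow of a contact form $\lambda$ on $M$ has zero topological entropy, then there are smooth functions $f_n$, converging uniformly to $0$, such that every $e^{f_n}\lambda$ is Bott-integrable.
\end{theorem}

For example, every star-shaped energy level in $\R^4$ with zero entropy is a uniform limit of integrable star-shaped levels. The entropy hypothesis cannot be dropped, because entropy is $C^0$-lower semicontinuous at a $C^\infty$-generic contact form~\cite{ADMP}. We stress that Theorem~\ref{main3} approximates the contact form, that is, the Hamiltonian. It does not assert convergence of the flows. Manifolds with positive first Betti number are not treated in this paper.

\section{Preliminaries}

\subsection{Linear interpolation}

Fix a positive volume form $\Omega$ on $M$.

\begin{lemma}\label{lem_interp}
Let $\alpha_0,\alpha_1$ be $1$-forms and write $d\alpha_i=i_{W_i}\Omega$. Suppose that the inequalities $\alpha_0>0$ and $e^{-K}\alpha_0\leq\alpha_1\leq e^K\alpha_0$ hold on both $W_0$ and $W_1$. Then $\alpha_s=(1-s)\alpha_0+s\alpha_1$ is a positive contact form and $d(\alpha_0,\alpha_s)\leq K$, for all $s\in[0,1]$.
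\end{lemma}

\begin{proof}
With $W_s=(1-s)W_0+sW_1$ we have $\alpha_s\wedge d\alpha_s=\alpha_s(W_s)\Omega>0$, and the function $x=\alpha_1(W_s)/\alpha_0(W_s)$ takes values in $[e^{-K},e^K]$. Gray's isotopy satisfies $\psi_s^*\alpha_s=e^{f_s}\alpha_0$, where
\[
\dot f_s\circ\psi_s^{-1}=\frac{\dot\alpha_s(W_s)}{\alpha_s(W_s)}=\frac{x-1}{1-s+sx}.
\]
The last expression increases with $x$. For $x=e^{\pm K}$ it has constant sign, and its integral over $[0,1]$ is $\pm K$.
\end{proof}

\subsection{Spectral invariants}

The following theorem is the only input from pseudo-holomorphic curves or gauge theory in the proofs of Theorems~\ref{main1}, \ref{main2} and~\ref{main3}. Its last assertion rests on~\cite{CGHR}.

\begin{theorem}[Hutchings~\cite{elem}]\label{thm_ck}
Every contact form $\alpha$ on a closed $3$-manifold has invariants $c_k(\alpha)\in(0,\infty)$, $k\geq1$, which are unchanged by diffeomorphisms and satisfy:
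\begin{itemize}
\item $c_k(r\alpha)=rc_k(\alpha)$ for constants $r>0$, and $c_k(e^f\alpha)\geq c_k(\alpha)$ if $f\geq0$;
\item $c_k(\alpha)$ is a finite sum of periods of closed Reeb orbits;
\item $c_k(\alpha)^2/(2k)\to\vol(\alpha)$ as $k\to\infty$.
\end{itemize}
\end{theorem}

The functions $\log c_k$ are all $1$-Lipschitz for $d$. Hence they extend to $\X$, and the Weyl law $c_k^2/(2k)\to\vol$ holds at every point of $\X$.

\begin{lemma}\label{lem_variation}
Let $\alpha_s$, $s\in[0,1]$, be a smooth path of contact forms with $c_k(\alpha_s)<A$. If $\int_c\dot\alpha_s<0$ for all $s$ and all closed Reeb orbits $c$ of $\alpha_s$ of period at most $A$, then $c_k(\alpha_1)\leq c_k(\alpha_0)$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem the hypotheses survive $C^\infty$-small perturbations of the path. After a generic one, $\alpha_s$ is nondegenerate for almost every $s$, as in~\cite{irie}. Near such an $s$ there are finitely many sums of periods below $A$. Each is a smooth function of the parameter, with derivative a sum of integrals $\int_c\dot\alpha_s$. Thus the Lipschitz function $s\mapsto c_k(\alpha_s)$ has negative derivative almost everywhere.
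\end{proof}

\subsection{Linking with invariant measures}\label{ssec_linking}

Here and in \S\ref{sec_models}, $X$ is any vector field that is a positive multiple of $R$, and periods and invariant measures refer to $X$. Linking numbers of closed orbits, positivity of weighted links and the ratio bounds in Proposition~\ref{prop_models}~iii) do not depend on this choice.

Let $L$ be a finite set of prime closed orbits. Near $\gamma\in L$ take polar coordinates $(t,r,\vartheta_0)$ with $t,\vartheta_0\in\R/\Z$, $dt\wedge dr\wedge d\vartheta_0>0$ and $dt(X)=1/T(\gamma)$ along $\gamma$. Adding the tori $\{r=0\}$ to $M\setminus L$ gives a compact manifold $N_L$, to which the flow $\phi^s$ of $X$ extends smoothly. On the torus over $\gamma$ it is the suspension of a circle diffeomorphism, with some real rotation number $\theta$ in the coordinates $(t,\vartheta_0)$.

Since $H_1(M;\Q)=0$, a class in $H^1(N_L;\R)$ is freely determined by its periods on the meridians. For $\Delta=\sum_{\gamma\in L}w_\gamma\gamma$ with real coefficients, choose a closed $1$-form $b$ on $N_L$ with meridional periods $w_\gamma$. We say that $b$ \emph{represents} $\Delta$. Its integral over a loop in $M\setminus L$ is the linking number of that loop with $\Delta$. Set
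\[
\lk(\Delta,\mu)=\int_{N_L}b(X)\,d\hat\mu,
\]
where $\hat\mu$ is an invariant lift of $\mu$. The lift does not matter, because all invariant probability measures on a boundary torus have the same asymptotic cycle. By compactness of the set of lifts, $\lk(\Delta,\cdot)$ is continuous on $\M$. For $\Delta=\mu=\gamma$ this is the rotation number of the introduction. For $X=R$, Stokes' theorem gives
\begin{equation}\label{eq_action}
\lk(\gamma,\vv)=T(\gamma).
\end{equation}

On the universal cover of the torus over $\gamma$ put
\[
\vartheta=\frac1S\int_0^S\Big(\vartheta_0\circ\phi^s-\frac{\theta s}{T(\gamma)}\Big)ds .
\]
Then $\vartheta-\vartheta_0$ is periodic, $\partial\vartheta/\partial\vartheta_0>0$ and $(d\vartheta-\theta\,dt)(X)=O(1/S)$. Extend $\vartheta$ independently of $r$. So for any $\epsilon>0$ there are coordinates $(t,r,\vartheta)$ near $\partial N_L$ in which $|(d\vartheta-\theta\,dt)(X)|<\epsilon$. We call them \emph{$\epsilon$-adapted}.

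\begin{lemma}\label{lem_gauge}
Suppose $A<\lk(\Delta,\mu)<B$ for all $\mu\in\M$, where $B=\infty$ is allowed. If $\epsilon$ is small enough, then for any $\epsilon$-adapted coordinates $\Delta$ has a representative $b$ such that $A<b(X)<B$ on $N_L$ and
\begin{equation}\label{eq_normal}
b=\lk(\Delta,\gamma)\,dt+w_\gamma(d\vartheta-\theta\,dt)
\end{equation}
near the torus over each $\gamma\in L$.
\end{lemma}

\begin{proof}
Let $b'$ be the average of $(\phi^s)^*b_0$ over $s\in[0,S]$, where $b_0$ is any representative. Limits of long orbit averages are invariant measures, so $A<b'(X)<B$ for large $S$. The right side $b''$ of~\eqref{eq_normal} satisfies the same inequalities near the boundary if $\epsilon$ is small, since $A<\lk(\Delta,\gamma)/T(\gamma)<B$. The forms $b'$ and $b''$ have the same values on the meridian and on the asymptotic cycle, so $b''-b'=dG$ on a collar. Put $b=b'+d(\kappa(r)G)$, where $0\leq\kappa\leq1$ has small support, equals $1$ near $0$, and has $\sup|r\kappa'(r)|$ small. Since $dr(X)=O(r)$, the function $b(X)$ is uniformly close to a convex combination of $b'(X)$ and $b''(X)$.
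\end{proof}

\section{Topological lemmas and constructions}\label{sec_models}

In this section we prove Proposition~\ref{prop_models} and compare the spectral invariants of the points $S(\Gamma)$.

\subsection{Model forms}

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$.

\begin{definition}
Let $L\subset M$ be a nonempty oriented link whose components are labelled by rational numbers $w_\gamma>0$ and real numbers $a_\gamma>0$. A \emph{model form} of type $(L,w,a)$ is a nowhere vanishing $1$-form $\eta$ on $M$ with the following property. The components of $L$ have disjoint tubular neighborhoods $\{r\leq2\}$, with polar coordinates oriented as in \S\ref{ssec_linking}, on which
\begin{equation}\label{eq_model}
\eta=a_\gamma\,dt+\chi(r)\,w_\gamma(d\vartheta-\theta\,dt)
\end{equation}
for some $\theta=\theta_\gamma\in\R$, and outside of which $\eta$ is closed.
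\end{definition}

For a model form, $d\eta=f\,i_V\Omega$, where $f\geq0$ is supported in the shells $\{1/2\leq r\leq1\}$ and $V$ is a positive multiple of $\partial_t+\theta\partial_\vartheta$. In particular $\eta(V)>0$ and
\begin{equation}\label{eq_volume}
\int_M\eta\wedge d\eta=\sum_\gamma w_\gamma a_\gamma .
\end{equation}

\begin{lemma}\label{lem_unique}
Two model forms $\eta,\eta'$ of the same type are related by an orientation-preserving diffeomorphism.
\end{lemma}

\begin{proof}
Adding an integer multiple of $t$ to $\vartheta$ preserves the shape of~\eqref{eq_model}. So by uniqueness of tubular neighborhoods we may assume that both forms use the same coordinates. On $N=M\setminus\{r<1\}$ they are closed and have the same meridional periods, so they represent the same rational class. Comparing periods on longitudes shows that $\theta=\theta'$. Thus $\eta=\eta'$ on the tubes.

Each form defines a fibration of $N$ over a circle, which restricts to a fibration of $\partial N$. Cohomologous fibrations of a compact $3$-manifold are isotopic~\cite{wald,LB}. Hence $\varphi^*\eta'=\eta$ for a diffeomorphism $\varphi$ of $N$ isotopic to the identity. By uniqueness of collars tangent to the fibers, we may assume that near $\partial N$ it preserves $r$ and is independent of $r$. On a boundary torus choose linear coordinates $(x,y)$ in which $\eta$ is a constant multiple of $dx$. There $\varphi(x,y)=(x+x_0,y+g(x,y))$ with $g$ periodic. Multiplying $g$ by a cut-off function of $r$ preserves the identity $\varphi^*\eta'=\eta$ and turns $\varphi$ into a translation near $\partial N$. Translations extend over the tubes and preserve~\eqref{eq_model}.
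\end{proof}

\begin{lemma}\label{lem_limit}
Let $\eta$ be a model form and $\beta$ a $1$-form with $\eta\wedge d\beta>0$. Then $\eta+\tau\beta$ is a contact form for small $\tau>0$. As $\tau\to0$ it converges in $\X$ to a point $[\eta]$ which does not depend on $\beta$.
\end{lemma}

\begin{proof}
Let $\beta'$ be another such form, and write $d\beta=i_W\Omega$, $d\beta'=i_{W'}\Omega$. Since $\eta$ is positive on $W$, $W'$ and $V$, we have $|\beta|+|\beta'|\leq C\eta$ on all non-negative combinations of these vectors. So Lemma~\ref{lem_interp} applies to $\eta+\tau\beta$ and $\eta+\tau'\beta'$ with $K=O(\tau+\tau')$.
\end{proof}

\subsection{Inflating a weighted link}

Let $b$ be as in Lemma~\ref{lem_gauge}. For small $\delta>0$ define a smooth form $\eta_\delta$ on $M$, equal to $b$ outside the tubes $\{r\leq\delta\}$ and to
\[
\lk(\Delta,\gamma)\,dt+\chi(r/\delta)\,w_\gamma(d\vartheta-\theta\,dt)
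\]
inside them. It depends linearly on $b$. On the shells $\{\delta/2\leq r\leq\delta\}$ put $V=(\partial_t+\theta\partial_\vartheta)/T(\gamma)$. Inside a tube, $\eta_\delta$ is a convex combination of $b$ and $\lk(\Delta,\gamma)\,dt$. Hence for small $\delta$
\begin{equation}\label{eq_bounds}
A<\eta_\delta(X)<B,\qquad A<\eta_\delta(V)<B,\qquad |V-X|=O(\delta),
\end{equation}
where the norm is taken in a metric on $M$.

Suppose that $\Delta=\Gamma$ is a positive weighted link and $A\geq0$. We allow $L$ to contain further orbits of weight zero; near those, $\eta_\delta$ is closed. Then $\eta_\delta$ is a model form for the link underlying $\Gamma$, with $a_\gamma=\lk(\Gamma,\gamma)$. Indeed, $\vartheta$ does not occur in $\eta_\delta$ for $r\leq\delta/2$. There we may interpolate between $\vartheta$ and $\vartheta_0$, and after rescaling $r$ we obtain smooth polar coordinates as in~\eqref{eq_model}. Moreover $\eta_\delta\wedge d\lambda>0$ because $\eta_\delta(X)>0$. We define
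\[
S(\Gamma)=[\eta_\delta].
\]

\begin{proof}[Proof of Proposition~\ref{prop_models}]
Lemmas~\ref{lem_unique} and~\ref{lem_limit} show that $S(\Gamma)$ is well defined and satisfies i). Its volume is $\lk(\Gamma,\Gamma)$ by~\eqref{eq_volume}.

For ii), take $X=R$, $A=e^{-K}$ and $B=e^K$. The vector field dual to $d(\eta_\delta+\tau\lambda)$ is a non-negative combination of $R$ and $V$, and $\lambda(V)=1+O(\delta)$. The value of $\eta_\delta(V)$ does not depend on $\delta$. So by~\eqref{eq_bounds}, Lemma~\ref{lem_interp} applies to $\lambda$ and $\eta_\delta+\tau\lambda$ when $\delta$ and then $\tau$ are small. Let $\tau\to0$.

For iii), apply Lemma~\ref{lem_gauge} with $A=0$ and $B=\infty$ to $e^K\Gamma^0-\Gamma^1$ and to $\Gamma^1-e^{-K}\Gamma^0$, in the same coordinates. Both $\Gamma^i$ are positive linear combinations of these two elements. The same combinations of the resulting forms are model forms $\eta^i_\delta$ for $\Gamma^i$. They satisfy $0<e^{-K}\eta^0_\delta<\eta^1_\delta<e^K\eta^0_\delta$ on $X$ and on $V$. Apply Lemma~\ref{lem_interp} to the forms $\eta^i_\delta+\tau\lambda$ and let $\tau\to0$.
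\end{proof}

\begin{lemma}\label{lem_compare}
Let $\Gamma^0,\Gamma^1$ be weighted links with $1/2<\lk(\Gamma^i,\mu)<3/2$ for all $\mu\in\M$. If $\lk(\Gamma^1,\gamma)<\lk(\Gamma^0,\gamma)$ for every prime closed orbit $\gamma$ of period at most $8c_k(S(\Gamma^0))$, then $c_k(S(\Gamma^1))\leq c_k(S(\Gamma^0))$.
\end{lemma}

\begin{proof}
Let $L$ be the union of the two links and put $A_k=4c_k(S(\Gamma^0))$. Write $\Gamma^1-\Gamma^0=\sum_{\gamma\in L}v_\gamma\gamma$. Choose $\epsilon$ so small that Lemma~\ref{lem_gauge} applies to both links with bounds $1/2$ and $3/2$, and that
\begin{equation}\label{eq_gap}
\lk(\Gamma^1-\Gamma^0,\gamma)+\epsilon|v_\gamma|T(\gamma)<0\quad\text{for all $\gamma\in L$ with $T(\gamma)\leq2A_k$}.
\end{equation}
Construct $\eta^0_\delta,\eta^1_\delta$ in common $\epsilon$-adapted coordinates and put
\[
\alpha_s=(1-s)\eta^0_\delta+s\eta^1_\delta+\tau\lambda .
\]
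Here $\tau=\tau(\delta)>0$ is so small that $d(\alpha_i,S(\Gamma^i))\leq\delta$ for $i=0,1$. By Lemma~\ref{lem_interp}, the $\alpha_s$ are contact forms with $d(\alpha_0,\alpha_s)\leq\log3$. So $c_k(\alpha_s)<A_k$ for small $\delta$. It suffices to check the remaining hypothesis of Lemma~\ref{lem_variation} for small $\delta$.

If it fails, then along a sequence $\delta\to0$ there are closed orbits $c_\delta$ of some $\alpha_s$, of action at most $A_k$, with $\int_{c_\delta}(\eta^1_\delta-\eta^0_\delta)\geq0$. Parametrize $c_\delta$ so that its velocity is a convex combination of $X$ and $V$. By~\eqref{eq_bounds} its period is at most $2A_k$, and a subsequence converges to the $j$-fold cover of a prime closed orbit $\gamma$ of $X$ with $T(\gamma)\leq2A_k$. If $\gamma\notin L$, the integral eventually equals $j\,\lk(\Gamma^1-\Gamma^0,\gamma)<0$. If $\gamma\in L$, note that $d\vartheta-\theta\,dt$ vanishes on $V$ and is smaller than $\epsilon$ in absolute value on $X$. So the upper limit of the integrals is at most $j$ times the left side of~\eqref{eq_gap}. Both cases give a contradiction.
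\end{proof}

\section{Approximating invariant measures}

We want to define $S$ on invariant measures. To this end we close up long orbit segments by perturbations with very thin support, and show that linking numbers converge, however thin the supports are.

\subsection{Closing orbits}

Fix finitely many flow boxes $B_j=D_j\times(-3t_0,3t_0)$ with disjoint closures. Here $D_j\subset\R^2$ is an open disk, and $R=\partial_t$, $d\lambda=dx\wedge dy$ in the coordinates $(x,y,t)$. Choose them so that every orbit meets one of the sets $D_j'\times\{0\}$, for smaller open disks $D_j'\Subset D_j$. Let $\zeta(t)$ be the usual smooth step function built from $e^{-1/t}$, equal to $0$ for $t\leq-t_0$ and to $1$ for $t\geq t_0$. Let $H_0$ be a radial Hamiltonian, supported in the open unit disk, whose flow rotates each circle at an angular speed in $[0,\pi]$, equal to $\pi$ for radii at most $2/3$.

Let $p,p'\in D_j'$ be at small distance $2e>0$. For $|s|\leq1$ let $\Psi$ be the shear $(x,y)\mapsto(x,y+s(x^2-e^2))$ followed by the orientation-preserving isometry taking $(e,0),(-e,0)$ to $p,p'$. We call $I=\Psi([-2e,2e]\times\{0\})$ a \emph{connecting arc}. The arcs for different values of $s$ meet only at $p$ and $p'$. For $0<\sigma<e$ define $H$ by
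\[
H\circ\Psi(x,y)=2e\sigma\,H_0(x/2e,\,y/\sigma).
\]
Its support shrinks to $I$ as $\sigma\to0$. Its time-one map exchanges $p$ and $p'$, and the germ of this map at $p'$ does not depend on $\sigma$.

Take finitely many such functions $H$, with disjoint supports of diameter at most $\rho$, and add the terms $\zeta'(t)H\,dt$ to $\lambda$. The kernel of the differential of the new form is spanned by the vector field $X$ equal to $\partial_t+\zeta'(t)X_H$ on the supports and to $R$ elsewhere. We have $|H|+|X-R|\leq C\rho$. So for small $\rho$ the new form is a contact form, and $X$ is a positive multiple of its Reeb field. We call such $X$ \emph{admissible of size $\rho$}. In particular $R$ is admissible of every size. Inside $B_j$, every orbit of an admissible field has the form
\begin{equation}\label{eq_strand}
t\mapsto\big(Q(\cos\kappa\zeta(t),\sin\kappa\zeta(t)),\,t\big),
\end{equation}
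where $\kappa\in[0,\pi]$ and $Q:\R^2\to\R^2$ is a polynomial map of degree at most $2$.

\subsection{A linking estimate}

Since $M$ is parallelizable, it has a frame $E_1,E_2,E_3$ that equals the coordinate frame on each $B_j$. For $v\in\R^3$ let $\varphi_v$ be the time-one map of $\sum v_iE_i$. For nearby points $x,y$ define $u(x,y)\in\R^3$ by $\varphi_{u(x,y)}(x)=y$. Well inside a box, $u(x,y)=y-x$.

We regard oriented arcs as $1$-currents. An $X$-invariant measure $\mu$ gives the closed current $\beta\mapsto\int\beta(X)\,d\mu$. For small $\delta>0$, average $(\varphi_v)_*Z$ against a smooth radial probability density supported in $\{|v|<\delta\}$. This turns any $1$-current $Z$ into a smooth $2$-form $\omega_Z$, which is closed if $Z$ is. Let $P$ be the operator from Hodge theory that assigns a primitive to each closed $2$-form, and put
\[
\Lambda_\delta(Z,Z')=Z'(P\omega_Z).
\]
This bilinear form has a smooth kernel on $M\times M$. For closed curves $c,c'$ it is the average over $v$ of $\lk(\varphi_v(c),c')$. It is symmetric on closed currents, because $\varphi_v^{-1}=\varphi_{-v}$.

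\begin{lemma}\label{lem_estimate}
There are $C,\delta_0>0$ with the following property. Let $X$ be admissible of size $\delta\leq\delta_0$, let $\Gamma$ be a weighted link of $X$, and let $\mu$ be an $X$-invariant measure. Then
\[
|\lk(\Gamma,\mu)-\Lambda_\delta(\mu,\Gamma)|\leq\frac C\delta\,(\mu\times\Gamma)\{(x,y):\dist(x,y)\leq C\delta\}.
\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants independent of $X$ and $\delta$. For disjoint arcs $c,c'$ write $u=u(c(t),c'(t'))$ and
\[
G(c,c')=\iint_{|u|\leq\delta}\frac{|\det(u,\partial_tu,\partial_{t'}u)|}{|u|^3}\,dt\,dt'.
\]
This is the area swept out by $u/|u|$ on the unit sphere, counted with multiplicity. If $c,c'$ are closed, then for almost every $v$ the difference $\lk(\varphi_v(c),c')-\lk(c,c')$ is a signed count of the pairs $(t,t')$ for which $u$ lies on the segment from $0$ to $v$. Averaging over $v$, we get
\begin{equation}\label{eq_gauss}
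|\Lambda_\delta(c,c')-\lk(c,c')|\leq G(c,c').
\end{equation}

\emph{Step 1.} Fix a small $\ell>0$ and take $\delta_0\ll\ell$. We claim that $G(c,c')\leq C$ for disjoint $X$-orbit segments of duration at most $\ell$. We may assume that $|u|\leq\delta$ somewhere. Then either both segments are orbits of $R$, or both lie well inside one box.

In the first case, the derivative of $u(x,y)$ along $(R(x),R(y))$ vanishes on the diagonal, so $|\partial_tu+\partial_{t'}u|\leq C|u|$. The integrand is therefore at most $C|u\times\partial_{t'}u|/|u|^2$. Fix $t$. The curve $t'\mapsto u$ is short, has speed bounded below, and has bounded acceleration. If $|u|$ attains its minimum $m$ at $t_1$, and $s=t'-t_1$, then
\[
|u|^2\geq(m^2+s^2)/C,\qquad |u\times\partial_{t'}u|\leq C(m+s^2).
\]
So the integral in $t'$ is at most $C\int_{-\ell}^{\ell}(m+s^2)/(m^2+s^2)\,ds\leq C$.

In the second case $u=c'(t')-c(t)$, and both segments have the form~\eqref{eq_strand}. The fibers of the map $(t,t')\mapsto u/|u|$ thus belong to a single family of sets, with finitely many real parameters, that is definable using the exponential function and restricted analytic functions. By o-minimality~\cite{vdDM}, the number of connected components is bounded in such a family. Regular preimages are isolated points of a fiber, so the area formula proves the claim.

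\emph{Step 2.} By linearity we may take $\Gamma=\gamma$ to be a single orbit. Let $b$ represent it, and let $c$ be an orbit segment in $M\setminus\gamma$ of duration $S\geq1$. Equip $c$ with the time measure. We claim that
\begin{equation}\label{eq_segment}
\Big|\int_cb-\Lambda_\delta(c,\gamma)\Big|\leq\frac C\delta\,(c\times\gamma)\{\dist\leq C\delta\}+C',
\end{equation}
where $C'$ denotes constants that may depend on $X$, $\delta$ and $b$, but not on $c$.

Cut $c$ and $\gamma$ into segments of duration between $\ell/2$ and $\ell$. Suppose that $|u|\leq\delta$ at a point $(t,t')$ of a pair of these segments. Since $|X-R|\leq C\delta$, Gronwall's inequality gives $\dist(c(t+s),\gamma(t'+s+s'))\leq C\delta$ for $|s|\leq\ell$ and $|s'|\leq\delta$. These parameter sets have area $4\ell\delta$ and bounded overlap. By Step 1, $G(c,\gamma)$ is bounded by the right side of~\eqref{eq_segment}; the pairs at the ends of $c$ are absorbed in $C'$.

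Now close up $c$. From each endpoint lying in a fixed tubular neighborhood of $\gamma$, go radially to the boundary of that neighborhood. Then join the two ends by a path of bounded length outside it. The added arcs contribute at most $C'$ to $\int b$ and to $\Lambda_\delta$. They also contribute at most $C'$ to $G$. Indeed, for a radial arc, parametrized by $r$ and based at $\gamma(t_1)$, the norm $|u|$ is comparable to $r+|t'-t_1|$ near $(0,t_1)$ and the determinant is $O(|u|^2)$. Now~\eqref{eq_segment} follows from~\eqref{eq_gauss}.

By passing to limits, \eqref{eq_segment} also holds for orbit segments on the boundary torus of $N_\gamma$. Integrate it over the initial point of $c$ with respect to $\hat\mu$, divide by $S$, and let $S\to\infty$.
\end{proof}

Taking $\delta=\delta_0$ gives a constant $C_0=C_0(\lambda)$ such that
\begin{equation}\label{eq_bounded}
|\lk(\Gamma,\mu)|\leq C_0\,|\Gamma|\,|\mu|
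\end{equation}
for all admissible fields of size $\delta_0$.

\subsection{The approximating links}

Call an $R$-invariant measure \emph{diffuse} if every orbit has measure zero, and \emph{tame} if it is the sum of a diffuse measure and a weighted link, either of which may vanish. An orbit of positive measure is closed, so tame measures are dense among invariant measures in the total variation norm.

\begin{lemma}\label{lem_approx}
Consider a finite collection of tame measures. There are admissible fields $X_{n,n'}$ of size $1/n$, for large integers $n\leq n'$, that equal $R$ near the link parts of these measures. For each measure $m$ in the collection, $X_{n,n'}$ has weighted links $\Gamma_n[m]$ and $\Gamma_{n'}[m]$ with the properties below. Limits are taken as $n\to\infty$, uniformly in $n'$, and suprema run over $X_{n,n'}$-invariant probability measures.
\begin{itemize}
\item[a)] For each index $l$, the isotopy class, weights and rotation numbers of the link $\bigcup_m\Gamma_l[m]$ are the same for all the fields in which it occurs.
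\item[b)] $|\Gamma_n[m]|\to|m|$ and $\sup_\mu|\lk(\Gamma_n[m]-\Gamma_{n'}[m],\mu)|\to0$.
\item[c)] If $m=c\vv$ then $\sup_\mu|\lk(\Gamma_n[m],\mu)-c|\to0$.
\item[d)] If, along a subsequence, closed orbits $\gamma_n$ of $X_{n,n}$ converge to the $j$-fold cover of $\gamma\in\P(\lambda)$, then $\lk(\Gamma_n[m],\gamma_n)\to j\,\lk(\gamma,m)$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a set \emph{null} if it has measure zero for all the diffuse parts. At stage $n$ we choose finitely many orbit segments and connecting arcs, such that the orbits meeting the arcs form a null set.

Let $m'\neq0$ be one of the diffuse parts. For $m'$-almost every $x$, the point $x$ is recurrent and its forward orbit equidistributes to some $\mu_x\in\M$. Moreover $\int\mu_x\,dm'=m'$. By the law of large numbers there are such points $x_1,\dots,x_N$ for which $(|m'|/N)\sum\mu_{x_i}$ is within $1/n$ of $m'$, in a fixed metric for the weak topology. We can take all the points of this stage on distinct orbits. We can also require these orbits to avoid the link parts and the segments and arcs of earlier stages, since this excludes only a null set. Move each $x_i$ along its orbit to a point $p_i$ in some $D_j'\times\{0\}$.

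If $p_i$ is periodic, keep its orbit and let $T_i$ be its period. Otherwise take the segment from $p_i$ to a return point $p_i'$ in the same disk, with duration $T_i$ very large and $p_i'$ very close to $p_i$, and choose a connecting arc for $p_i,p_i'$. If the returns are close enough, these arcs have diameter less than $1/n$ and are disjoint from each other, from the link parts, and from all earlier segments and arcs. The arcs for different parameters $s$ are disjoint away from $p_i,p_i'$. So for all but countably many $s$ the orbits through the arc form a null set, and the arc meets the segments and periodic orbits of the present stage only at $p_i,p_i'$. Choose such an $s$.

Define $X_{n,n'}$ using the arcs of stages $n$ and $n'$. Take $\sigma$ so small that the supports have the disjointness properties just listed for the arcs, as far as these two stages and the link parts are concerned. Then each chosen segment closes up to a prime closed orbit. Give it a rational weight very close to $|m'|/(NT_i)$, and do the same for the periodic orbits that we kept. Together with the link part of $m$, these orbits form $\Gamma_n[m]$. We can thus arrange that $\Gamma_n[m]\to m$ weakly. Varying $\sigma$ changes the link by an isotopy and leaves the linearized return maps unchanged, hence also the rotation numbers. This proves a).

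The link parts cancel in b) and are absent in c). Fix forms $b$ representing them. Since the points $p_i$ are chosen before the returns $p_i'$, we can also arrange that $|b(X_{n,n}-R)|\leq1/n$. In the situation of d), every limit of the measures $\gamma_n$, lifted to the domain of $b$, is then an $R$-invariant lift of $j\gamma$, provided the same bound is imposed on $X_{n,n}-R$ in a fixed metric on that domain. This proves d) for the link parts. So from now on we may assume that $m$ is diffuse.

In a flow box, $m$ is the product of $dt$ with a transverse measure without atoms. Hence, with $B(x,r)$ denoting metric balls,
\[
\omega(\delta):=\frac C\delta\sup_x m(B(x,2C\delta))\to0\quad\text{as }\delta\to0.
\]
Lemma~\ref{lem_estimate}, weak convergence and the smoothness of the kernel of $\Lambda_\delta$ give
\begin{equation}\label{eq_conv}
\limsup_{n\to\infty}\ \sup_\mu|\lk(\Gamma_n[m],\mu)-\Lambda_\delta(\mu,m)|\leq\omega(\delta),
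\end{equation}
and likewise for $\Gamma_{n'}[m]$. This proves b). The current of $\vv$ is the $2$-form $d\lambda$, so $\Lambda_\delta(\vv,\mu)$ is the average over $v$ of $\int((\varphi_v)_*\lambda)(X_{n,n'})\,d\mu$. This equals $1+O(\delta+1/n)$, and c) follows. For d), note that $\Lambda_\delta(\gamma_n,m)\to j\Lambda_\delta(\gamma,m)$, while Lemma~\ref{lem_estimate} for $R$ gives $|\Lambda_\delta(\gamma,m)-\lk(\gamma,m)|\leq T(\gamma)\omega(\delta)$. Combine this with~\eqref{eq_conv} and let $\delta\to0$.
\end{proof}

\section{Existence of weighted links}

\subsection{A comparison principle}

Fix a rational number $s_0$ with $0<s_0<1/(4C_0)$. For $\mu\in\M$ and $c\geq0$ we use the convention $\lk(c\vv,\mu)=c$.

\begin{proposition}\label{prop_comparison}
Let $\nu_0,\nu_1$ be tame measures such that $\lk(\gamma,\nu_1)<\lk(\gamma,\nu_0)$ for all $\gamma\in\P(\lambda)$. Then $|\nu_1|\leq|\nu_0|$. If in addition each $\nu_i$ is a weighted link or a multiple of $\vv$, then every diffuse $\mu\in\M$ satisfies
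\[
|\nu_1|+s_0\lk(\nu_1,\mu)\leq|\nu_0|+s_0\lk(\nu_0,\mu).
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem_approx} to $\vv,\mu,\nu_0,\nu_1$; for the first assertion take $\mu=0$. For small rational $\tau>0$ and $i=0,1$ put
\[
\Theta_n=\Gamma_n[\vv]+s_0\Gamma_n[\mu],\qquad \Gamma^i_n=\Theta_n+\tau\Gamma_n[\nu_i].
\]
By c) and~\eqref{eq_bounded}, for large $n$ the function $\lk(\Gamma^i_n,\cdot)$ takes values in $[2/3,4/3]$ on the invariant probability measures of $X_{n,n'}$. By b), the ratio $\lk(\Gamma^i_{n'},\cdot)/\lk(\Gamma^i_n,\cdot)$ tends to $1$ uniformly on these measures. By a) and Proposition~\ref{prop_models}~i), the point $S(\Gamma^i_n)$ does not depend on which of the fields is used to define it. Proposition~\ref{prop_models}~iii), applied to $X_{n,n'}$, now shows that $S(\Gamma^i_n)$ is a Cauchy sequence. Let $S^i\in\X$ be its limit.

Fix $k$ and a number $A>8c_k(S^0)$. For large $n$, every prime closed orbit $\gamma_n$ of $X_{n,n}$ of period at most $A$ satisfies $\lk(\Gamma^1_n,\gamma_n)<\lk(\Gamma^0_n,\gamma_n)$. Otherwise a sequence of exceptions would converge to a cover of some $\gamma\in\P(\lambda)$, and d) would give $\lk(\gamma,\nu_1)\geq\lk(\gamma,\nu_0)$. So Lemma~\ref{lem_compare} applies, and in the limit $c_k(S^1)\leq c_k(S^0)$.

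This holds for every $k$. The Weyl law on $\X$ gives $\vol(S^1)\leq\vol(S^0)$, that is,
\[
\lim_{n\to\infty}\big(\lk(\Gamma^1_n,\Gamma^1_n)-\lk(\Gamma^0_n,\Gamma^0_n)\big)\leq0.
\]
Expand, use~\eqref{eq_bounded} on the terms quadratic in $\tau$, and divide by $2\tau$. We get
\[
\limsup_{n\to\infty}\lk\big(\Theta_n,\Gamma_n[\nu_1]-\Gamma_n[\nu_0]\big)\leq\tau C_0(|\nu_0|^2+|\nu_1|^2).
\]
The left side does not depend on $\tau$, so it is non-positive. By b) and c), $\lk(\Gamma_n[\vv],\Gamma_n[\nu_i])\to|\nu_i|$. This proves the first assertion. For the second, $\lk(\Gamma_n[\mu],\Gamma_n[\nu_i])\to\lk(\nu_i,\mu)$, by d) if $\nu_i$ is a weighted link and by c) if it is a multiple of $\vv$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_links}}

If i) fails, then the constant function $1$ lies outside the closed convex cone in $C^0(\M)$ generated by the functions $\lk(\gamma,\cdot)$, $\gamma\in\P(\lambda)$. By the Hahn--Banach theorem there is a signed measure on $\M$ with positive total mass that is non-positive on this cone. Let $\nu_1,\nu_0$ be the barycenters of its positive and negative parts. Since $\lk(\gamma,\cdot)$ is continuous and linear, these invariant measures satisfy
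\[
|\nu_1|>|\nu_0|,\qquad \lk(\gamma,\nu_1)\leq\lk(\gamma,\nu_0)\quad\text{for all }\gamma\in\P(\lambda).
\]
Add $\epsilon\vv$ to $\nu_0$, with $\epsilon>0$ so small that the first inequality persists. By~\eqref{eq_action} the second now holds with a margin of $\epsilon T(\gamma)$. By~\eqref{eq_bounded}, both inequalities hold strictly after $\nu_0,\nu_1$ are replaced by tame measures close to them in total variation. This contradicts Proposition~\ref{prop_comparison}.

For ii), by~\eqref{eq_action} we can apply Proposition~\ref{prop_comparison} to $(\nu_1,\nu_0)=(\Gamma,(1+\epsilon)\vv)$ and to $(\nu_1,\nu_0)=((1-\epsilon)\vv,\Gamma)$. For diffuse $\mu\in\M$ we obtain
\[
\big||\Gamma|-|\vv|\big|\leq\epsilon|\vv|,\qquad \big||\Gamma|-|\vv|+s_0(\lk(\Gamma,\mu)-1)\big|\leq\epsilon(|\vv|+s_0).
\]
Hence $|\lk(\Gamma,\mu)-1|\leq(1+2|\vv|/s_0)\epsilon$. An ergodic measure that is not diffuse is carried by a closed orbit, and then the same bound holds by hypothesis. The ergodic decomposition gives it for all $\mu\in\M$.\qed

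\section{Constructing integrable contact forms}

Here we prove Theorem~\ref{main3}. Suppose that the Reeb flow of $\lambda$ has zero entropy. By Propositions~\ref{prop_links} and~\ref{prop_models} there are positive weighted links $\Gamma$ with $d(\lambda,S(\Gamma))$ arbitrarily small. Bott-integrability is invariant under diffeomorphisms. So it suffices to show that each such $S(\Gamma)$ is a limit in $\X$ of Bott-integrable forms.

\subsection{The monodromy}

Let $L$ be the link underlying $\Gamma$, and let $b$ represent $\Gamma$ with $b(R)>0$. Its class is rational, so $b$ defines a fibration of $N_L$ over a circle. The fiber $\Sigma$ is a compact connected cross-section to the flow. An ergodic measure on $N_L$ is carried either by $M\setminus L$ or by a boundary torus, and in both cases it has zero entropy. By the variational principle and Abramov's formula, the return map of $\Sigma$ has zero topological entropy. Its Nielsen--Thurston decomposition therefore has no pseudo-Anosov component~\cite{FLP}.

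The return map is thus isotopic to a diffeomorphism $f$ of the following kind. It preserves an area form and a union $\mathcal A$ of disjoint annuli that includes a collar of $\partial\Sigma$. It has finite order outside $\mathcal A$. It permutes the annuli by maps $(x,y)\mapsto\pm(x+g(y),y)$, in coordinates in which the area form is a constant multiple of $dx\wedge dy$.

Such an $f$ preserves a Morse--Bott function $F$ that depends only on $y$ on each annulus. To construct $F$ outside $\mathcal A$, lift a Morse function from the quotient orbifold that has a nondegenerate extremum at each cone point and is a regular function of $y$ near the boundary. Extend it invariantly over the annuli by Morse functions of $y$, chosen even if the annulus is flipped by a power of $f$, and regular at $\partial\Sigma$.

\subsection{The contact form}

Identify $N_L$ with the mapping torus of $f$, preserving the fibration. The area form induces a closed $2$-form $\omega$ with $b\wedge\omega>0$. The function $F$ induces a Morse--Bott function that is constant along $\ker\omega$. Near each boundary component, the twist form of $f$ gives a free $T^2$-action that preserves $b$, $\omega$ and $F$, and in whose linear coordinates $b$ has constant coefficients. Choose these coordinates $(t,\vartheta)$ so that the $\vartheta$-circles are the oriented meridians of $L$ and the $t$-circles are oriented longitudes. Then
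\[
b=a_\gamma\,dt+w_\gamma(d\vartheta-\theta\,dt),\qquad a_\gamma=\lk(\Gamma,\gamma),
\]
for some $\theta\in\R$. Attach solid tori $\{r\leq2\}$ using these coordinates. This recovers $(M,L)$ up to diffeomorphism, and~\eqref{eq_model} extends $b$ to a model form $\eta$ of the type that defines $S(\Gamma)$.

Near $r=2$ we have $\omega=i_{W(r)}(dt\wedge dr\wedge d\vartheta)$, where $W(r)$ is a constant vector field on each torus and $b(W(r))>0$. Any $2$-form of this shape is closed. Extend $W$ by setting $W(r)=r(\partial_t+\theta\partial_\vartheta)$ for $r\leq1$, and interpolate within the half-plane $\{b>0\}$ for $1\leq r\leq2$. This extends $\omega$ to a smooth closed form on $M$ with $\eta\wedge\omega>0$. Extend $F$ by a function of $r$ with nondegenerate critical points, equal to $r^2$ plus a constant near the core.

Since $H^2(M;\R)=0$ we can write $\omega=d\beta$. By Lemmas~\ref{lem_unique} and~\ref{lem_limit}, the contact forms $\eta+\tau\beta$ converge to $S(\Gamma)$ as $\tau\to0$. Their Reeb fields span $\ker\omega$ outside the solid tori and preserve $r$ inside them. So they preserve $F$, and Theorem~\ref{main3} is proved.\qed

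\section{Topological invariance}\label{sec_top}

Here we prove Theorem~\ref{main2}. Let $\iota=1$ if $h$ preserves orientation, and $\iota=-1$ otherwise. The next lemma is a version of Naishul's theorem~\cite{naishul}.

\begin{lemma}\label{lem_rotation}
For all $\gamma_1,\gamma_2\in\P(\lambda)$ we have $\lk(h\gamma_1,h\gamma_2)=\iota\,\lk(\gamma_1,\gamma_2)$.
\end{lemma}

\begin{proof}
Only the case $\gamma_1=\gamma_2=\gamma$ needs an argument. Let $\epsilon>0$. In adapted coordinates, $\gamma$ has a representative $b$ of the form~\eqref{eq_normal}. So we can choose $b$ and a closed tubular neighborhood $U$ of $\gamma$ such that every orbit segment $c\subset U\setminus\gamma$ satisfies
\[
\Big|\int_cb-\lk(\gamma,\gamma)\int_cdt\Big|\leq\epsilon\int_cdt,
\]
and such that $h(c)$ satisfies the corresponding inequality for $h\gamma$.

There are arbitrarily long such segments with endpoints in a fixed compact subset of $U\setminus\gamma$. Indeed, if the points whose forward or backward orbit stays in $U$ have positive volume, this follows from Poincar\'e recurrence. Otherwise almost every point near $\gamma$ reaches $\partial U$ in both time directions, and takes a long time to do so.

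Pass to a sequence of such segments with convergent endpoints, and close them up in $U\setminus\gamma$ by short arcs and one fixed path. This changes all the integrals by bounded amounts. For the resulting loops, $h$ preserves $\int dt$ and multiplies the linking number with the core by $\iota$. Hence $|\lk(h\gamma,h\gamma)-\iota\,\lk(\gamma,\gamma)|\leq2\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Proposition~\ref{prop_links} there are positive weighted links $\Gamma$ of $\lambda$ and $\Gamma'$ of $\lambda'$. Both $\lk(\Gamma',h\Gamma)$ and $\lk(\Gamma,h^{-1}\Gamma')$ are positive, so $\iota=1$ by Lemma~\ref{lem_rotation}. In dimension three, smooth links related by an orientation-preserving homeomorphism are also related by an orientation-preserving diffeomorphism. So if $h$ preserves periods, the marked spectra agree and Theorem~\ref{main1} gives $d(\lambda,\lambda')=0$.

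In general, we claim that $h\Gamma$ is positive. Let $\mu'$ be an ergodic probability measure for $\lambda'$. If it is carried by a closed orbit, then $\lk(h\Gamma,\mu')>0$ by Lemma~\ref{lem_rotation}. Otherwise choose a recurrent point $h(x)$, not on $h\Gamma$, that is Birkhoff-generic for the lift of $\mu'$. Let $T_n'\to\infty$ be times at which its orbit converges to $h(x)$, and let $T_n$ be the corresponding times for $x$. By compactness, $h$ maps orbit segments of duration $1$ to segments of bounded duration. So $T_n/T_n'$ is bounded below by a positive constant. Close up the segments starting at $x$ by short arcs to get loops $c_n$. Since $\Gamma$ has a representative with $b(R)>0$, we have $\lk(\Gamma,c_n)\geq cT_n$ for some $c>0$ and all large $n$. Therefore
\[
\lk(h\Gamma,\mu')=\lim_{n\to\infty}\frac{\lk(h\Gamma,h(c_n))}{T_n'}=\lim_{n\to\infty}\frac{\lk(\Gamma,c_n)}{T_n'}>0,
\]
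which proves the claim. By Proposition~\ref{prop_models}, $S(\Gamma)=S(h\Gamma)$, and this point is at finite distance from both $\lambda$ and $\lambda'$. Hence $d(\lambda,\lambda')<\infty$ and the contact structures are isomorphic.
\end{proof}

\end{document}
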